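\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}

\begin{document}

\title{Localization in wires with singular disorder and an arbitrary
background}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $H_0$ be a real block Jacobi matrix with bounded
blocks and uniformly invertible hopping, for instance the Laplacian
on a strip plus an arbitrary bounded potential. Independent random
variables are added to the diagonal of $H_0$. They may be
two-valued and need not be identically distributed. It is shown that
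the resulting operator has pure point spectrum and exhibits
exponential dynamical localization, and, for bounded variables, that
the upper half of the singular values of the transfer matrices grow
exponentially at every energy. No stationarity and no algebraic
condition is assumed. On a strip, it is enough that the disorder
sits on one boundary row.
\end{abstract}

\section{Introduction}

\noindent The simplest description of an electron in a disordered
medium is the Anderson model on $\Z$, in which i.i.d.\ random
variables are added to the diagonal of the discrete Laplacian. Its
spectrum is almost surely pure point, with exponentially decaying
eigenfunctions. This phenomenon, known as localization, was
established by Kunz and Souillard (1980) for variables with a
bounded density, and by Carmona et al.\ (1987) for all non-constant
variables with a finite moment of some positive order; see
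Jitomirskaya and Zhu (2019) for a short proof and Hurtado (2026:1)
for a weaker moment condition. Singular distributions, such as the
two-valued ones that describe a binary alloy, are the hard case,
since averaging over the value at one site has no smoothing effect.
The proofs that cover them start from the theorem of Furstenberg
(1963) on the growth of random matrix products.\medskip

\noindent A wire of width $w$ has transfer matrices of size
$2w\times 2w$, and growth of their norm is no longer sufficient: all
the $w$ largest singular values have to grow. For i.i.d.\ matrices
this follows from the theorem of Goldsheid and Margulis (1989), once
the group that they generate is known to be Zariski dense in the
symplectic group; see also Goldsheid (1995). On this basis,
localization with singular potentials was proved on strips by Klein
et al.\ (1990), and for more general wires with i.i.d.\ coefficients
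by Macera and Sodin (2022).\medskip

\noindent It is natural to ask what happens when the disorder is
added to a medium that is already inhomogeneous, say one with a
quasi-periodic or a completely irregular potential. For variables
with densities, spectral averaging is still available, see e.g.\
Delyon et al.\ (1985). For singular variables and $w=1$,
localization was proved by Gorodetski and Kleptsyn (2024), using the
non-stationary version of Furstenberg's theorem in Gorodetski and
Kleptsyn (2022). Hurtado (2024, 2026:2) treats non-stationary models
on $\Z^2$ and $\Z^3$ near the edge of the spectrum. For wires with
$w\geq 2$ the problem has, as far as we know, remained open. The
non-stationary growth theorems of Gorodetski and Kleptsyn (2022) and
Goldsheid (2022) concern only the largest singular value, and the
algebraic criterion does not apply, because the matrices are no
longer drawn from one distribution.\medskip

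\noindent Our aim is to solve this problem. The \emph{sites} of the
wire are the pairs $x=(k,i)\in\Z\times\{1,\ldots,w\}$, and those
with a given $k$ form \emph{column} $k$. We write $\psi(x)$ for the
value of a function at a site and $\psi(k)$ for the vector of its
values in a column. The operator is
$$
(H\psi)(k)=B_k\psi(k+1)+B_{k-1}^{\top}\psi(k-1)+(A_k+V_k)\psi(k)
$$
on $\ell^2(\Z;\mathbb{C}^w)$. Here $A_k=A_k^\top$ and $B_k$ are
deterministic real matrices, and $V_k$ is the diagonal matrix formed
by the real random variables $V_x$ in column $k$. A real function
$\varphi$ is said to \emph{solve the equation in column $k$ at
energy $E$} if $(H\varphi)(k)=E\varphi(k)$. We make the following
assumptions, where $K\geq 1$ and $d,p>0$ are constants and $D$ is
the set of sites that carry the disorder.

\begin{itemize}
\item[(A)] The norms of $A_k$, $B_k$ and $B_k^{-1}$ are at most $K$
for all $k$.

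\item[(B)] The $V_x$ are independent and $P(|V_x|\leq d)\geq p$ for
all $x$. For $x\in D$, the conditional variance of $V_x$ given
$|V_x|\leq d$ is at least $p$.

\item[(C)] For each bounded interval $I$ there are $R\geq 1$ and
$\beta>0$ with the following property. If $\varphi$ solves the
equation in the columns $k+1,\ldots,k+R$ at an energy in $I$, for
some potential with values in $[-d,d]$, then
$$
\sum_{x\in D\textrm{ in these columns}}\varphi(x)^2\ \geq\
\beta\sum_{j=k}^{k+R+1}|\varphi(j)|^2.
$$
\end{itemize}

\noindent Some condition like (C) is necessary, since a row that is
free of disorder and decoupled from the others may carry absolutely
continuous spectrum. A solution is determined by its values in two
adjacent columns, and therefore (C) follows from (A) when $D$
consists of all sites. On the usual strip, with an arbitrary bounded
background potential, (C) holds with $R=2w$ as soon as $D$ contains
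the row $i=1$. Indeed, the equation at $(k,i)$ expresses
$\varphi(k,i+1)$ through nearby values in the rows $i$ and $i-1$, so
$2w$ consecutive values in the first row determine two full columns.
The setting also includes every bounded real symmetric band matrix
$(h_{jk})$ on $\Z$ of range $w$ with $\inf_j|h_{j,j+w}|>0$, since
grouping the sites $w$ at a time makes $B_k$ triangular. (For
two-valued potentials with long-range hopping, see also Liu et al.\
(2026).)\medskip

\noindent For a bounded open interval $I$, define the eigenfunction
correlator
$$
Q_I(j,k)=\sup_f\|f(H)(j,k)\|,
$$
where $f(H)(j,k)$ is the $w\times w$ block of $f(H)$ indexed by the
columns $j$ and $k$, and $f$ ranges over the Borel functions with
$|f|\leq 1$ that vanish outside $I$. This quantity dominates the
blocks of $e^{-itH}1_I(H)$ at all times $t$. Throughout, $c$ and $C$
are positive constants that depend only on $w,K,d,p,I,R$ and $\beta$.

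\begin{theorem}\label{th:loc}
Assume (A)--(C). For each bounded open interval $I$ and all
$j,k\in\Z$,
$$
\E[Q_I(j,k)]\leq Ce^{-c|j-k|}.
$$
Almost surely, $H$ has pure point spectrum and all its
eigenfunctions decay exponentially.
\end{theorem}

\noindent Write $\hat\varphi(k)=(\varphi(k),\varphi(k+1))\in\R^{2w}$.
The equation in column $k$ is equivalent to
$\hat\varphi(k)=T_k\hat\varphi(k-1)$ for an invertible transfer
matrix $T_k=T_k(E)$. Let $\Pi_n=T_n\cdots T_1$. The second theorem
is the non-stationary form of the statement that no Lyapunov
exponent vanishes.

\begin{theorem}\label{th:growth}
Assume (A)--(C) and that $|V_x|\leq d$ for all $x$. For each bounded
interval $I$, all $E\in I$ and all $n\geq 1$, the $w$ largest
singular values of $\Pi_n(E)$ exceed $e^{cn}$ with probability at
least $1-Ce^{-cn}$.
\end{theorem}

\noindent To our knowledge, both theorems are new already for
two-valued disorder on a strip of width two with a general bounded
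background, and this is the case to keep in mind. The constants come
from compactness arguments and are not explicit. The proofs use that
the coefficients are real and that the hopping is invertible, and we
make no claim without these assumptions.\medskip

\noindent Our truncation of the potential comes from an unrelated problem, the
construction by Deijfen and Jonasson (2006) of stationary graphs on
$\Z$ with prescribed degrees. They first handle bounded degrees, by
a method that tolerates a general input sequence. They then cut the
degrees at a level $d$, and confine the influence of the high
vertices by a notion of claimed vertices, which is controlled by
greedily selecting a sparse subfamily from a cover by intervals. Our
other steps resemble theirs. The bounded case is solved uniformly in the
background, and can therefore be applied between the high sites. The
objects that are claimed are now solutions at different energies,
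and a greedy selection shows that few claims are needed to cover all
solutions that are large in a given column. This replaces both the
Wegner estimate and the multiscale analysis.\medskip

\noindent The bounded case requires a tool of another kind, the
invariance principle of Ledrappier (1986), which we apply to the
part of the transfer matrices with exponent zero. Comparing two
holonomies along a loop is a standard use of this principle, see
Bonatti et al.\ (2003) and Avila and Viana (2010). Testing energies
determined by one region against an independent region is familiar
from von Dreifus and Klein (1989), and the final passage to dynamics
follows del Rio et al.\ (1996) and Germinet and De Bi\`evre
(1998).\medskip

\noindent Section 2 deals with bounded potentials and proves Theorem
\ref{th:growth}. In Section 3 the high sites are separated from the
low ones, and it is shown that an eigenfunction is unlikely to be
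large in two distant columns. Theorem \ref{th:loc} is derived from
this in Section 4.

\section{A basic estimate}

\noindent We begin with some notation that is used in the whole
paper. For $u=(u_0,u_1)$ and $v=(v_0,v_1)$ in $\R^{2w}$, define the
Wronskian
$$
W_k(u,v)=v_0\cdot B_ku_1-u_0\cdot B_kv_1.
$$
This is a non-degenerate antisymmetric form with
$|W_k(u,v)|\leq K|u||v|$. We abbreviate
$W_k(\hat\varphi(k),\hat\chi(k))$ to $W_k(\varphi,\chi)$. If
$\varphi$ solves the equation in column $k$ with potential $V$ at
energy $E$, and $\chi$ does so with potential $V'$ at energy $E'$,
then direct substitution gives Green's formula
\begin{equation}\label{eq:green}
W_k(\varphi,\chi)-W_{k-1}(\varphi,\chi)=
\varphi(k)\cdot(E-E'+V_k'-V_k)\chi(k).
\end{equation}
In particular, $T_k$ carries $W_{k-1}$ to $W_k$. A subspace
$L\subset\R^{2w}$ is \emph{Lagrangian at $k$} if it has dimension
$w$ and $W_k$ vanishes on it. Every subspace on which $W_k$ vanishes
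is contained in a Lagrangian one. The map
$(u_0,u_1)\mapsto(u_0,B_ku_1)$ identifies the Lagrangian subspaces
at $k$ with a fixed compact set of subspaces, continuously in $B_k$.
For a matrix $\Pi$, let
$$
s(\Pi,L)=\min\{|\Pi v|:\,v\in L,\,|v|=1\}.
$$
Finally, note that (A)--(C) are preserved, with the same constants,
when $\Z$ is translated or reflected.

\begin{prop}\label{prop:basic}
Assume (A)--(C) and that $|V_x|\leq d$ for all $x$, and let $I$ be a
bounded interval. For all $E\in I$, all $n\geq 1$ and all $L$ that
are Lagrangian at 0,
$$
P\big(s(\Pi_n,L)\leq e^{cn}\big)\leq Ce^{-cn}.
$$
\end{prop}

\noindent The $w$th largest singular value of $\Pi_n$ is at least
$s(\Pi_n,L)$, so the proposition contains Theorem
\ref{th:growth}.\medskip

\noindent Replacing $A_k$ by $A_k-E$ and enlarging $K$, we may
assume that $E=0$. By a \emph{background} we mean a sequence
$\xi=(A_k,B_k,D_k,\mu_k)_{k\in\Z}$, where $D_k=\{i:(k,i)\in D\}$ and
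$\mu_k$ is the law of $V_k$, a product measure on $[-d,d]^w$, such
that (A), (B) and the inequality in (C) at energy 0 hold with the
given constants. These conditions are closed when the $\mu_k$ are
given the weak topology. The backgrounds hence form a compact metric
space $\cX$, which is invariant under the shift $\sigma$. Write
$P_\xi$ for the law of the potential in the background $\xi$, and
fix $C_0$ such that $\log\|T_k^{\pm 1}\|\leq C_0$ always
holds.\medskip

\noindent We first study stationary backgrounds. Let $\nu$ be an
ergodic shift invariant probability measure on $\cX$, and let
$\omega=(\xi,V)$, where $\xi$ has law $\nu$ and $V$ has conditional
law $P_\xi$. The law of $\omega$ is a factor of the product of $\nu$
and an i.i.d.\ sequence, and is thus ergodic. By Oseledets' theorem
(see Arnold (1998; Chapter 3)), there is almost surely a splitting
$$
\R^{2w}=U_k\oplus N_k\oplus S_k,
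$$
respected by the transfer matrices, into the sums of the Oseledets
spaces with positive, zero and negative exponent. The space $S_k$
consists of the values $\hat\varphi(k)$ of the solutions that decay
exponentially to the right, and is determined by $\xi$ and
$\{V_j\}_{j>k}$. Likewise $U_k$ corresponds to exponential decay to
the left, and is determined by $\xi$ and $\{V_j\}_{j\leq k}$. The
space $N_k$ corresponds to the space $N(\omega)$ of solutions on
$\Z$ that grow at most subexponentially in both directions.

The Wronskian of two solutions is constant, so two Oseledets spaces
are orthogonal for $W_k$ unless their exponents add up to zero. With
$\perp$ denoting orthogonality for $W_k$, it follows that
$\dim U_k=\dim S_k$, that $W_k$ is non-degenerate on $N_k$, and that
\begin{equation}\label{eq:perp}
S_k^\perp=S_k\oplus N_k,\qquad U_k^\perp=U_k\oplus N_k.
\end{equation}

\noindent We will use the following result of Ledrappier (1986); see
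also Avila and Viana (2010).

\begin{quote}
\emph{Invariance principle.} Let $\tau$ be an invertible measure
preserving map of a standard probability space, and let $\cF$ be a
sub-$\sigma$-algebra with $\tau^{-1}\cF\subset\cF$ whose iterates
under $\tau$ generate all measurable sets. Let $G$ be an
$\cF$-measurable function with values in $GL(q,\R)$ such that
$\log\|G^{\pm1}\|$ are integrable and all Lyapunov exponents of $G$
over $\tau$ coincide. Then every measurable family
$\{\lambda_\omega\}$ of probability measures on the projective space
of $\R^q$ with $G(\omega)\lambda_\omega=\lambda_{\tau\omega}$ almost
surely agrees almost surely with an $\cF$-measurable family.
\end{quote}

\noindent Two lemmas prepare the proof of Proposition
\ref{prop:basic}. The first one takes the place of the theorem of
Goldsheid and Margulis.

\begin{lemma}\label{lemma:zero}
For every ergodic $\nu$, we have $N(\omega)=\{0\}$ almost surely.
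\end{lemma}

\noindent \textbf{Proof of Lemma \ref{lemma:zero}:} The dimension
$q$ of $N(\omega)$ is almost surely constant. Assume that $q>0$.
Since projective space is compact, there is a measurable family of
probability measures $\lambda_\omega$ on the lines in $N(\omega)$
that is equivariant under the shift (Arnold (1998; Section 1.5)). We
will show that $\lambda_\omega$ is carried by solutions that vanish
on $D$, which contradicts (C).\medskip

\noindent By (\ref{eq:perp}), the map
$\varphi\mapsto\hat\varphi(k)+S_k$ is an isomorphism from
$N(\omega)$ to $S_k^\perp/S_k$, and it preserves the Wronskian. Let
$\cF$ be generated by $\xi$ and $\{V_j\}_{j>0}$, and choose an
$\cF$-measurable basis of $S_0^\perp/S_0$ that is orthonormal for
the quotient norm. In this basis and its shift, the map
$S_0^\perp/S_0\to S_1^\perp/S_1$ induced by $T_1$ is an
$\cF$-measurable matrix $G$, which is bounded and has a bounded
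inverse. All exponents of $G$ are zero. Indeed, the quotient norm of
$\hat\varphi(n)$ is at most $e^{o(n)}$ for each
$\varphi\in N(\omega)$. If $\varphi\neq 0$ it is also at least
$e^{-o(n)}$, because $\varphi$ has a non-zero constant Wronskian
with some other element of $N(\omega)$. We may therefore apply the
invariance principle to $G$, and in the same way to $\sigma^{-1}$
and the maps induced by $T_0^{-1}$ on $U_0^\perp/U_0$. After
shifting, this gives the following for all $k$.

\begin{itemize}
\item[(i)] The image of $\lambda_\omega$ in the projective space of
$S_k^\perp/S_k$ is almost surely a function of $\xi$ and
$\{V_j\}_{j>k}$.

\item[(ii)] The image of $\lambda_\omega$ in the projective space of
$U_k^\perp/U_k$ is almost surely a function of $\xi$ and
$\{V_j\}_{j\leq k}$.
\end{itemize}

\noindent Fix a site $x$ in column $k$, and let $\omega'$ be
obtained from $\omega$ by replacing $V_x$ with a conditionally
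independent copy $V_x'$. Then $\omega'$ has the same law as
$\omega$. We work on the event that $x\in D$ and
$\Delta=V_x-V_x'\neq 0$. Neither $S_k$ nor $U_{k-1}$ is affected by
the replacement. We can hence define isomorphisms
$h^+,h^-:N(\omega)\to N(\omega')$ by requiring that
$$
\widehat{h^+\varphi}(k)-\hat\varphi(k)\in S_k,\qquad
\widehat{h^-\varphi}(k-1)-\hat\varphi(k-1)\in U_{k-1}.
$$
Both preserve the Wronskian, and by (i) and (ii) both almost surely
carry $\lambda_\omega$ to $\lambda_{\omega'}$. Consequently the map
$g=(h^+)^{-1}h^-$ of $N(\omega)$ preserves $\lambda_\omega$, as well
as the Wronskian $W$ on $N(\omega)$.\medskip

\noindent To identify $g$, take $\varphi,\chi\in N(\omega)$ and put
$\varphi'=h^-\varphi$. By (\ref{eq:perp}) and the definition of
$h^\pm$,
$$
W(g\varphi,\chi)=W_k(\varphi',h^+\chi)=W_k(\varphi',\chi),\qquad
W(\varphi,\chi)=W_{k-1}(\varphi',\chi).
$$
Subtracting and using (\ref{eq:green}), we get
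\begin{equation}\label{eq:loop}
W(g\varphi-\varphi,\chi)=\Delta\,\varphi'(x)\chi(x).
\end{equation}
Let $e\in N(\omega)$ be the element with $W(e,\chi)=\chi(x)$ for all
$\chi\in N(\omega)$. If $e=0$, then all of $N(\omega)$ vanishes at
$x$. Assume that $e\neq 0$. By (\ref{eq:loop}) we have
$g\varphi=\varphi+f(\varphi)e$, where
$f(\varphi)=\Delta\,(h^-\varphi)(x)$. Since $g$ preserves $W$, it
follows that $f(\varphi)\chi(x)=f(\chi)\varphi(x)$ for all $\varphi$
and $\chi$, so that $f(\varphi)=t\varphi(x)$ for some $t\in\R$.

We claim that $t\neq 0$. Otherwise every element of $N(\omega')$
vanishes at $x$, and thus solves the equation for $\omega$ too. Then
$N(\omega')\subset N(\omega)$, and equality holds because the
dimensions agree. This would give $e=0$.

Now $e(x)=W(e,e)=0$, and hence
$$
g^n\varphi=\varphi+nt\varphi(x)e.
$$
If $\varphi(x)\neq 0$, the line through $g^n\varphi$ converges to
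the line through $e$, which is different from the line through
$\varphi$. By Poincar\'e's recurrence theorem, the lines with
$\varphi(x)\neq 0$ therefore have $\lambda_\omega$-measure zero.
This conclusion involves only $\omega$, and given $\omega$ the event
$\Delta\neq 0$ has positive probability when $x\in D$. It hence
holds almost surely for all $x\in D$, which is the contradiction we
were looking for.\hfill$\Box$\medskip

\noindent It follows that $S_k$ is Lagrangian at $k$. The second
lemma says that it avoids any Lagrangian subspace given in advance.

\begin{lemma}\label{lemma:trans}
Let $\nu$ be ergodic. For $\nu$-almost every $\xi$, we have
$P_\xi(L\cap S_0\neq\{0\})=0$ for all $L$ that are Lagrangian at 0.
\end{lemma}

\noindent \textbf{Proof of Lemma \ref{lemma:trans}:} Take $\xi$ such
that all $S_k$ are Lagrangian $P_\xi$-almost surely, and let
$\mathcal{E}=\{L\cap S_0\neq\{0\}\}$. Fix $n\geq 0$, let $D'$ be the
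part of $D$ in the columns $n+1,\ldots,n+R$, and condition on the
potential outside $D'$. This fixes the Lagrangian subspaces $\Pi_nL$
and $S_{n+R}$. Let $Z$ be the space of functions that solve the
equation in the columns $n+1,\ldots,n+R$ and satisfy
$\hat\varphi(n)\in\Pi_nL$ and $\hat\varphi(n+R)\in S_{n+R}$. Then
$\mathcal{E}=\{Z\neq\{0\}\}$.

Suppose that two different values are offered at each site of $D'$.
We claim that one of the $2^{|D'|}$ resulting potentials has
$Z=\{0\}$. Choose one for which $\dim Z$ is minimal. If
$Z\neq\{0\}$, then by (C) there are $\varphi\in Z$ and $x\in D'$
with $\varphi(x)\neq 0$. Switch the value at $x$ and let $Z'$ be the
new space. For $\chi\in Z'$ we have
$W_n(\varphi,\chi)=W_{n+R}(\varphi,\chi)=0$, so summing
(\ref{eq:green}) gives $\varphi(x)\chi(x)=0$. Hence $\chi(x)=0$, and
consequently $\chi\in Z$. This shows that $Z'$ is a proper subspace
of $Z$, contrary to the minimality.

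Let the offered values be two independent copies of the potential on
$D'$. At a given site they differ with probability at least
$p/(2d^2)$, by (B), and each of the $2^{|D'|}$ combinations has the
law of the potential. The conditional probability that $Z=\{0\}$ is
therefore at least $c_1=(p/(4d^2))^{wR}$. Thus
$P_\xi(\mathcal{E}\,|\,V_1,\ldots,V_n)\leq 1-c_1$ for all $n$. Since
$\mathcal{E}$ is determined by $\{V_j\}_{j>0}$, L\'evy's zero-one
law gives $P_\xi(\mathcal{E})=0$.\hfill$\Box$\medskip

\noindent \textbf{Proof of Proposition \ref{prop:basic}:} For
$\xi\in\cX$, define
$$
F_n(\xi)=\min_L\E_\xi[\log s(\Pi_n,L)],
$$
where $L$ ranges over the Lagrangian subspaces at 0. The function
$F_n$ is continuous and $|F_n|\leq C_0n$. We have
$s(\Pi'\Pi,L)\geq s(\Pi',\Pi L)s(\Pi,L)$, and $\Pi_nL$ is Lagrangian
at $n$ and independent of $\{V_j\}_{j>n}$. Hence
\begin{equation}\label{eq:super}
F_{n+n'}(\xi)\geq F_n(\xi)+F_{n'}(\sigma^n\xi).
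\end{equation}

\noindent First we show that, for every shift invariant probability
measure $\nu$ on $\cX$,
\begin{equation}\label{eq:pos}
\liminf_{n\to\infty}F_n(\xi)/n>0\quad\textrm{for $\nu$-almost every
}\xi.
\end{equation}
By ergodic decomposition, we may assume that $\nu$ is ergodic. Let
$\gamma$ be the smallest positive exponent, so that
$s(\Pi_n,U_0)=e^{\gamma n+o(n)}$ almost surely. Fix a typical $\xi$
and let $L_n$ attain the minimum in $F_n(\xi)$. Pass to a
subsequence along which $F_n(\xi)/n$ tends to its lower limit and
$L_n$ tends to some $L$. By Lemmas \ref{lemma:zero} and
\ref{lemma:trans}, we have $\R^{2w}=U_0\oplus S_0$ and
$L\cap S_0=\{0\}$ almost surely. For large $n$ in the subsequence,
the $U_0$-components of the unit vectors in $L_n$ are then bounded
away from zero, while $\Pi_n$ tends to zero on $S_0$. It follows
that $s(\Pi_n,L_n)\geq e^{\gamma n-o(n)}$ almost surely, and Fatou's
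lemma shows that the lower limit in (\ref{eq:pos}) is at least
$\gamma$.\medskip

\noindent Next we show that $\min_{\cX}F_\ell>0$ for some $\ell$. If
not, there is for each $n$ a background $\xi^n$ with
$F_n(\xi^n)\leq 0$. Let $\nu_n$ be the empirical distribution of
$\xi^n,\sigma\xi^n,\ldots,\sigma^{n-1}\xi^n$, and let $\nu$ be a
weak limit point of $\{\nu_n\}$. Then $\nu$ is shift invariant. Fix
$\ell$ and take $n\geq 2\ell$. For each residue class modulo $\ell$,
cutting $[0,n]$ at the points of the class and using
(\ref{eq:super}) shows that the sum of $F_\ell(\sigma^j\xi^n)$ over
the $j\in[0,n)$ in the class is at most $3C_0\ell$. Hence
$\int F_\ell\,d\nu_n\leq 3C_0\ell^2/n$, so that
$\int F_\ell\,d\nu\leq 0$ for every $\ell$. This contradicts
(\ref{eq:pos}) and Fatou's lemma.\medskip

\noindent Now fix $\ell$ with $c_0=\min_{\cX}F_\ell>0$. Given $\xi$
and $L$, put
$$
X_t=\log s\big(T_{t\ell}\cdots T_{(t-1)\ell+1},\,
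\Pi_{(t-1)\ell}L\big).
$$
Then $|X_t|\leq C_0\ell$, and the conditional expectation of $X_t$
given $V_1,\ldots,V_{(t-1)\ell}$ is at least $c_0$. Since
$\log s(\Pi_n,L)\geq\sum_{t\leq n/\ell}X_t-C_0\ell$, the proposition
follows from Azuma's inequality.\hfill$\Box$

\section{A refined estimate}

\noindent Proposition \ref{prop:basic} concerns one energy at a
time, whereas the eigenvalues of $H$ depend on the potential. In
this section we pass to all energies simultaneously, and we also
drop the assumption that the potential is bounded. Fix a compact
interval $I$. For a finite interval $\Lambda=[a,b]$ of columns, let
$H_\Lambda$ be the restriction of $H$ to $\Lambda$. Its
eigenfunctions are taken to be real, of norm one, and zero outside
$\Lambda$. Given $\delta>0$, we call two columns $j,k\in\Lambda$
\emph{linked} if $H_\Lambda$ has an eigenfunction $\psi$ with
eigenvalue in $I$ such that
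$$
\min\{|\psi(j)|,|\psi(k)|\}\geq e^{-\delta|j-k|}.
$$

\begin{prop}\label{prop:link}
Assume (A)--(C). There is a constant $\delta>0$ such that, for all
$\Lambda$ and all $j,k\in\Lambda$, the probability that $j$ and $k$
are linked is at most $Ce^{-c|j-k|}$.
\end{prop}

\noindent Some terminology is needed. A \emph{left solution at $k$}
is a pair $(E,\varphi)$, where $E\in I$ and $\varphi$ solves the
equation in the columns $a,\ldots,k$ at energy $E$, with
$\varphi(a-1)=0$ and $\sum_{j=a}^k|\varphi(j)|^2\leq 1$. For a
\emph{right solution at $k$}, the equation is instead solved in the
columns $k+1,\ldots,b$, with $\varphi(b+1)=0$ and
$\sum_{j=k+1}^b|\varphi(j)|^2\leq 1$. The left solutions at $k$
depend only on $\{V_j\}_{j\leq k}$, and the right ones only on
$\{V_j\}_{j>k}$. If $(E,\varphi)$ and $(E',\chi)$ are two solutions
at $k$ of the same kind, then summing (\ref{eq:green}) gives
\begin{equation}\label{eq:gram}
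|W_k(\varphi,\chi)|=|E-E'|\,|\langle\varphi,\chi\rangle|,
\end{equation}
where the scalar product is over the columns in which the equation
is solved. The following definition involves a constant
$\theta\in(0,1)$, to be chosen later.

\begin{defi}
A centre is a pair $z=(E_*,\eta)\in I\times(0,\infty)$. A left or
right solution $(E,\varphi)$ at $k$ is claimed by $z$ if
$$
\eta\leq 2\theta|\hat\varphi(k)|^2\qquad\textrm{and}\qquad
(E-E_*)^2\leq\theta\eta|\hat\varphi(k)|^2.
$$
\end{defi}

\noindent A centre thus claims a solution if it predicts the energy
with an accuracy that is adapted to the size of the solution at $k$.
Behind a very large value of the potential a solution can be
arbitrarily small, so no net of energies fixed in advance would be
accurate enough. The number of centres that are needed is
nevertheless bounded, independently of $\Lambda$ and of the
potential.

\begin{lemma}\label{lemma:cover}
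Let $a\leq m<n\leq b$ and $\alpha>0$. For every value of
$\{V_j\}_{j>m}$ there is a set of at most
$81K^2w^4\theta^{-2}\alpha^{-4}$ centres such that each right
solution at $m$ with $|\varphi(n)|\geq\alpha$ is claimed by one of
them.
\end{lemma}

\noindent \textbf{Proof:} Consider only right solutions at $m$ with
$|\varphi(n)|\geq\alpha$, and write
$\eta(\varphi)=\theta|\hat\varphi(m)|^2$. These numbers are bounded
away from zero, since the potential is fixed and $I$ is compact. We
select solutions $(E_1,\varphi_1),(E_2,\varphi_2),\ldots$ as
follows. Among the solutions that are not yet claimed, take
$(E_r,\varphi_r)$ so that $\eta_r=\eta(\varphi_r)$ is at most twice
the infimum of $\eta(\varphi)$, and add the centre $(E_r,\eta_r)$.
The procedure stops when everything is claimed. Suppose that it runs
for at least $M$ steps. For $r<s\leq M$ we have $\eta_r\leq2\eta_s$,
and $(E_s,\varphi_s)$ is not claimed by $(E_r,\eta_r)$. Hence
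$E_r\neq E_s$ and
\begin{equation}\label{eq:sep}
q_{rs}:=\frac{\eta_r\eta_s}{(E_r-E_s)^2}<1.
\end{equation}

\noindent Fix $r$, and put $y_s=\eta_r/(E_s-E_r)$ for $s>r$. Then
$y_s^2=q_{rs}\eta_r/\eta_s<2$. For distinct $s,s'>r$, applying
(\ref{eq:sep}) to $s$ and $s'$ gives
$$
|y_s-y_{s'}|=\frac{\eta_r|E_s-E_{s'}|}{|E_s-E_r||E_{s'}-E_r|}>
\sqrt{q_{rs}q_{rs'}}.
$$
For $t\in(0,1]$, there are therefore at most $1+2\sqrt2/t\leq 4/t$
indices $s>r$ with $q_{rs}\geq t$. The $j$th largest of the numbers
$\{q_{rs}\}_{s>r}$ is thus at most $4/j$, and
$$
\sum_{s>r}\sqrt{q_{rs}}\leq 4\sqrt{M}.
$$
By (\ref{eq:gram}), we have
$|\langle\varphi_r,\varphi_s\rangle|\leq K\theta^{-1}\sqrt{q_{rs}}$.
For every choice of signs, it follows that
$$
\Big\|\sum_{r=1}^M\pm\varphi_r\Big\|^2\leq M+8K\theta^{-1}M^{3/2}
\leq 9K\theta^{-1}M^{3/2}.
$$
On the other hand, column $n$ contains a site $x$ with
$\sum_r|\varphi_r(x)|\geq M\alpha/w$, so for suitable signs the left
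hand side is at least $(M\alpha/w)^2$. This gives the stated bound
on $M$.\hfill$\Box$\medskip

\noindent Let $\cL_k(z)$ be the set of unit vectors
$\hat\varphi(k)/|\hat\varphi(k)|$ that come from left solutions at
$k$ claimed by $z$, and define $\cR_k(z)$ analogously from the right
solutions. The next lemma connects these sets to Proposition
\ref{prop:basic}.

\begin{lemma}\label{lemma:lagr}
For each $\kappa>0$ there is a $\theta_0=\theta_0(\kappa,w,K)>0$
such that, if $\theta\leq\theta_0$, then for all $z$ and $k$ the set
$\cL_k(z)$ lies within distance $\kappa$ of some subspace that is
Lagrangian at $k$. The same holds for $\cR_k(z)$.
\end{lemma}

\noindent \textbf{Proof:} Let $(E,\varphi)$ and $(E',\chi)$ be
solutions at $k$ of the same kind that are claimed by $z$. Then
$$
|E-E_*|\leq\sqrt{\theta\eta}\,|\hat\varphi(k)|\leq
\sqrt2\,\theta|\hat\varphi(k)||\hat\chi(k)|,
$$
and the same bound holds for $|E'-E_*|$. By (\ref{eq:gram}), it
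follows that $|W_k(u,v)|\leq 3\theta$ for all $u,v\in\cL_k(z)$, and
for all $u,v\in\cR_k(z)$. If the lemma failed, there would be
counterexamples with $\theta\to 0$. Along a subsequence, the
matrices $B_k$ converge and the closures of the sets converge in the
Hausdorff metric. The limiting Wronskian vanishes on the limiting
set, which is hence contained in a Lagrangian subspace. This
subspace is a limit of Lagrangian subspaces for the approximating
Wronskians, and we have a contradiction.\hfill$\Box$\medskip

\noindent We now truncate the potential. A site $x$ is \emph{high}
if $|V_x|>d$, and \emph{low} otherwise. A \emph{block} consists of
$\ell$ consecutive columns $k+1,\ldots,k+\ell$, and it is low if all
its sites are low. Its transfer matrix is
$T=T_{k+\ell}\cdots T_{k+1}$. The conditional laws of the $V_x$
given $|V_x|\leq d$ satisfy the assumptions of Proposition
\ref{prop:basic}. Applying the proposition to the wire and to its
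reflection, we can fix $\ell$ so that, conditionally on a block
being low,
\begin{equation}\label{eq:block}
P\big(s(T,L)\leq 3\big)\leq\frac1{16}\qquad\textrm{and}\qquad
P\big(s(T^{-1},L')\leq 3\big)\leq\frac1{16}
\end{equation}
for all $E\in I$, all $L$ that are Lagrangian at $k$ and all $L'$
that are Lagrangian at $k+\ell$. Let $\Gamma\geq 1$ bound
$\|T(E)^{\pm1}\|$ for all low blocks and all $E\in I$, and put
$\kappa=1/(4\Gamma)$. Finally, fix $\theta\leq\theta_0$ so small
that, for all low blocks and all $E,E'\in I$,
\begin{equation}\label{eq:cont}
\|T(E)^{\pm1}-T(E')^{\pm1}\|\leq 1\quad\textrm{if}\quad
|E-E'|\leq 2\theta.
\end{equation}
A low block is said to be \emph{left-trapped} by the centre
$z=(E_*,\eta)$ if $|T(E_*)v|\leq 2$ for some $v\in\cL_k(z)$, and
\emph{right-trapped} if $|T(E_*)^{-1}v|\leq 2$ for some
$v\in\cR_{k+\ell}(z)$.\medskip

\noindent \textbf{Proof of Proposition \ref{prop:link}:} We may
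assume that the two columns are $0$ and $n\geq 1$. For $0\leq m<n$,
let $\mathcal{A}_m$ be the event that they are linked by an
eigenfunction $\psi$ such that
$$
|\hat\psi(m)|=\min_{0\leq k<n}|\hat\psi(k)|.
$$
By reflection, it is enough to bound $P(\mathcal{A}_m)$ for
$m\geq(n-1)/2$. Divide the columns $1,\ldots,\ell\lfloor
m/\ell\rfloor$ into blocks, and let $J$ be the number of low ones.
Condition on the set of high sites, on the potential at these sites,
and on $\{V_j\}_{j>m}$. This fixes $J$, as well as a set of centres
as in Lemma \ref{lemma:cover} with $\alpha=e^{-\delta n}$. The
remaining variables are still independent. (The event
$\mathcal{A}_m$, and the trapping events for a fixed centre, are
semi-algebraic in the potential and hence measurable. We bound their
probabilities for fixed values of the conditioning variables, so no
measurable choice of centres or subspaces is required.)

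\begin{itemize}
\item[1.] \emph{On $\mathcal{A}_m$, one centre traps all low
blocks.} Let $E$ be the eigenvalue of $\psi$. Then $(E,\psi)$ is a
right solution at $m$ with $|\psi(n)|\geq\alpha$, and it is claimed
by one of the centres, say $z=(E_*,\eta)$. Since
$|\hat\psi(m)|\leq 1$, we have $|E-E_*|\leq 2\theta$. By the choice
of $m$, the pair $(E,\psi)$ is claimed by $z$, both as a left and as
a right solution, at every $k\in[0,m]$. Consider a low block
$k+1,\ldots,k+\ell$. If $|\hat\psi(k+\ell)|\leq|\hat\psi(k)|$, then
the vector $v=\hat\psi(k)/|\hat\psi(k)|\in\cL_k(z)$ satisfies
$|T(E)v|\leq 1$, and the block is left-trapped by (\ref{eq:cont}).
Otherwise it is right-trapped, for the same reason.

\item[2.] \emph{A given centre rarely traps a block.} Fix $z$ and a
low block, and condition also on the potential to the left of the
block. This determines $\cL_k(z)$, which by Lemma \ref{lemma:lagr}
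lies within distance $\kappa$ of a Lagrangian subspace $L$. If the
block is left-trapped, then $L$ contains a vector $v'$ with
$|v'|\geq 3/4$ and $|T(E_*)v'|\leq 9/4$, so that
$s(T(E_*),L)\leq 3$. By (\ref{eq:block}), this has conditional
probability at most $1/16$.

\item[3.] \emph{A given centre rarely traps all blocks.} Whether a
block is left-trapped does not depend on the potential to its right.
Revealing the potential from left to right, step 2 therefore shows
that $J'$ specified low blocks are all left-trapped with probability
at most $16^{-J'}$. The probability that at least $J/2$ low blocks
are left-trapped is hence at most $2^J16^{-J/2}=2^{-J}$. Revealing
the potential from right to left gives the same bound for
right-trapping.
\end{itemize}

\noindent By steps 1 and 3 and Lemma \ref{lemma:cover}, the
conditional probability of $\mathcal{A}_m$ is at most
$Ce^{4\delta n}2^{-J}$. The blocks are low independently, each with
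probability at least $p^{w\ell}$, and consequently
$$
P(\mathcal{A}_m)\leq Ce^{4\delta n}\E\big[2^{-J}\big]\leq
Ce^{4\delta n}\big(1-p^{w\ell}/2\big)^{\lfloor m/\ell\rfloor}.
$$
Since $m\geq(n-1)/2$ and $\ell$ does not depend on $\delta$, this is
exponentially small in $n$ if $\delta$ is small enough. Summing over
$m$ completes the proof.\hfill$\Box$

\section{The mean eigenfunction correlator}

\noindent It remains to convert Proposition \ref{prop:link} into a
bound on the correlator. We do this first in finite volume, by
assigning each eigenfunction to a column where it is largest. Let
$I$ be a compact interval, fix an orthonormal basis of
eigenfunctions of $H_\Lambda$, and write
$$
Q^\Lambda_I(j,k)=\sum_\psi|\psi(j)||\psi(k)|,
$$
where the sum is over the members of the basis with eigenvalue in
$I$.

\begin{prop}\label{prop:corr}
Assume (A)--(C). For all $\Lambda$ and all $j,k\in\Lambda$, we have
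$\E[Q^\Lambda_I(j,k)]\leq Ce^{-c|j-k|}$.
\end{prop}

\noindent \textbf{Proof:} Decreasing $\delta$ only makes links
rarer, so we may assume that $\delta\leq c/8$ in Proposition
\ref{prop:link}. Choose an integer $r_0$ such that
\begin{equation}\label{eq:r0}
(2r+1)e^{-2\delta r}+2\sum_{t\in\Z,\,t\geq r}e^{-2\delta t}<1
\quad\textrm{for all real }r\geq r_0.
\end{equation}
For $m\in\Lambda$, let $\rho_m$ be the smallest integer $r\geq r_0$
such that $m$ is not linked to any column at distance $r$ or more.
By Proposition \ref{prop:link}, we have $P(\rho_m>r)\leq Ce^{-cr}$,
and hence $\E[e^{4\delta\rho_m}]\leq C$.

Let $\psi$ be a member of the basis with eigenvalue in $I$, and
assign it to a column $m$ where $|\psi(m)|$ is maximal. Write
$|\psi(m)|=e^{-\delta r}$. If $|k-m|\geq\max\{r,\rho_m\}$, then $k$
is not linked to $m$, and so $|\psi(k)|<e^{-\delta|k-m|}$. If we had
$r>\rho_m$, this and (\ref{eq:r0}) would give $\|\psi\|<1$.Therefore $r\leq\rho_m$, that is,
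$$
|\psi(m)|\geq e^{-\delta\rho_m},\qquad\textrm{and}\qquad
|\psi(k)|\leq e^{\delta\rho_m}e^{-\delta|k-m|}\quad\textrm{for all }k.
$$
The sum of $|\psi(m)|^2$ over the whole basis equals $w$, so at most
$we^{2\delta\rho_m}$ eigenfunctions are assigned to $m$. It follows
that
$$
Q^\Lambda_I(j,k)\leq w\sum_{m\in\Lambda}e^{4\delta\rho_m}
e^{-\delta|j-m|-\delta|k-m|}.
$$
The expectation of the right hand side is at most
$C(1+|j-k|)e^{-\delta|j-k|}$.\hfill$\Box$\medskip

\noindent \textbf{Proof of Theorem \ref{th:loc}:} Let $I$ be a
bounded open interval with closure $\bar I$. The operator $H$ is a
bounded perturbation of a real diagonal matrix. It is hence
self-adjoint, with the finitely supported functions as a core, and
$H_{[-n,n]}$ converges to $H$ in the strong resolvent sense. If $f$
is continuous with compact support in $I$ and $|f|\leq 1$, we thus
have
$$
\|f(H)(j,k)\|=\lim_{n\to\infty}\|f(H_{[-n,n]})(j,k)\|\leq
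\liminf_{n\to\infty}Q^{[-n,n]}_{\bar I}(j,k).
$$
Since the spectral measures are finite Borel measures, the supremum
in $Q_I(j,k)$ is unchanged if it is restricted to a countable dense
set of such functions. The bound on $\E[Q_I(j,k)]$ now follows from
Fatou's lemma and Proposition \ref{prop:corr}.\medskip

\noindent As a consequence, we have almost surely that
\begin{equation}\label{eq:as}
\sum_{k\in\Z}e^{c|k|/2}Q_I(k,j)<\infty
\end{equation}
for all $j\in\Z$ and all $I=(-n,n)$, with $c=c(I)$. Let $1_x$ be the
indicator function of a site $x$. By (\ref{eq:as}), the orbit
$\{e^{-itH}1_I(H)1_x\}_{t\in\R}$ is relatively compact. By the RAGE
theorem (see Aizenman and Warzel (2015; Chapter 2)), a vector with a
relatively compact orbit belongs to the closed span of the
eigenfunctions. The vectors $1_I(H)1_x$ span a dense subspace, so
the spectrum is pure point.

Finally, let $E$ be an eigenvalue. By (\ref{eq:as}), each function
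$1_{\{E\}}(H)1_x$ decays exponentially. Those with $x$ in the
columns 0 and 1 span the eigenspace, because an eigenfunction that
is orthogonal to all of them vanishes in two adjacent columns, and
hence everywhere. Thus all eigenfunctions decay
exponentially.\hfill$\Box$

\section*{References}

\noindent Aizenman, M. and Warzel, S. (2015): \emph{Random
Operators: Disorder Effects on Quantum Spectra and Dynamics},
American Mathematical Society.\medskip

\noindent Arnold, L. (1998): \emph{Random Dynamical Systems},
Springer.\medskip

\noindent Avila, A. and Viana, M. (2010): Extremal Lyapunov
exponents: an invariance principle and applications, \emph{Invent.
Math.} \textbf{181}, 115-178.\medskip

\noindent Bonatti, C., G\'omez-Mont, X. and Viana, M. (2003):
G\'en\'ericit\'e d'exposants de Lyapunov non-nuls pour des produits
d\'eterministes de matrices, \emph{Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire} \textbf{20}, 579-624.\medskip

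\noindent Carmona, R., Klein, A. and Martinelli, F. (1987): Anderson
localization for Bernoulli and other singular potentials,
\emph{Comm. Math. Phys.} \textbf{108}, 41-66.\medskip

\noindent Deijfen, M. and Jonasson, J. (2006): Stationary random
graphs on $\Z$ with prescribed iid degrees and finite mean
connections, \emph{Electr. Commun. Probab.} \textbf{11},
336-346.\medskip

\noindent Delyon, F., L\'evy, Y. and Souillard, B. (1985): Anderson
localization for one- and quasi-one-dimensional systems, \emph{J.
Stat. Phys.} \textbf{41}, 375-388.\medskip

\noindent Dreifus, H. von and Klein, A. (1989): A new proof of
localization in the Anderson tight binding model, \emph{Comm. Math.
Phys.} \textbf{124}, 285-299.\medskip

\noindent Furstenberg, H. (1963): Noncommuting random products,
\emph{Trans. Amer. Math. Soc.} \textbf{108}, 377-428.\medskip

\noindent Germinet, F. and De Bi\`evre, S. (1998): Dynamical
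localization for discrete and continuous random Schr\"odinger
operators, \emph{Comm. Math. Phys.} \textbf{194}, 323-341.\medskip

\noindent Goldsheid, I. (1995): Zariski closure of subgroups of the
symplectic group and Lyapunov exponents of the Schr\"odinger
operator on the strip, \emph{Comm. Math. Phys.} \textbf{174},
347-365.\medskip

\noindent Goldsheid, I. (2022): Exponential growth of products of
non-stationary Markov-dependent matrices, \emph{Int. Math. Res.
Not.} \textbf{2022}, 6310-6346.\medskip

\noindent Goldsheid, I. and Margulis, G. (1989): Lyapunov indices of
a product of random matrices, \emph{Russian Math. Surveys}
\textbf{44:5}, 11-71.\medskip

\noindent Gorodetski, A. and Kleptsyn, V. (2022): Non-stationary
version of Furstenberg Theorem on random matrix products,
arXiv:2210.03805.\medskip

\noindent Gorodetski, A. and Kleptsyn, V. (2024): Non-stationary
Anderson localization, arXiv:2403.15970.\medskip

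\noindent Hurtado, O. (2024): Localization and unique continuation
for non-stationary Schr\"odinger operators on the 2D lattice,
arXiv:2405.10636.\medskip

\noindent Hurtado, O. (2026:1): Localization for heavy-tailed
Anderson models, \emph{J. Spectr. Theory} \textbf{16},
645-661.\medskip

\noindent Hurtado, O. (2026:2): Localization for non-stationary
Anderson models in three dimensions, arXiv:2603.17810.\medskip

\noindent Jitomirskaya, S. and Zhu, X. (2019): Large deviations of
the Lyapunov exponent and localization for the 1D Anderson model,
\emph{Comm. Math. Phys.} \textbf{370}, 311-324.\medskip

\noindent Klein, A., Lacroix, J. and Speis, A. (1990): Localization
for the Anderson model on a strip with singular potentials, \emph{J.
Funct. Anal.} \textbf{94}, 135-155.\medskip

\noindent Kunz, H. and Souillard, B. (1980): Sur le spectre des
op\'erateurs aux diff\'erences finies al\'eatoires, \emph{Comm.
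Math. Phys.} \textbf{78}, 201-246.\medskip

\noindent Ledrappier, F. (1986): Positivity of the exponent for
stationary sequences of matrices, in \emph{Lyapunov Exponents},
Lecture Notes in Math. \textbf{1186}, Springer, 56-73.\medskip

\noindent Liu, S., Shi, Y. and Zhang, Z. (2026): Localization and
unique continuation for the Anderson-Bernoulli model with long-range
hopping on $\Z$, arXiv:2607.03472.\medskip

\noindent Macera, D. and Sodin, S. (2022): Anderson localisation for
quasi-one-dimensional random operators, \emph{Ann. Henri Poincar\'e}
\textbf{23}, 4227-4247.\medskip

\noindent Rio, R. del, Jitomirskaya, S., Last, Y. and Simon, B.
(1996): Operators with singular continuous spectrum IV: Hausdorff
dimensions, rank one perturbations, and localization, \emph{J. Anal.
Math.} \textbf{69}, 153-200.

\end{document}
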